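\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{prob}{Problem}
\newtheorem{exam}{Example}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\X}{\mathfrak X}
\newcommand{\Y}{\mathfrak Y}
\newcommand{\Z}{\mathfrak Z}
\newcommand{\V}{\mathfrak V}
\newcommand{\W}{\mathfrak W}
\newcommand{\fE}{\mathfrak E}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\sP}{\mathsf P}
\newcommand{\E}{\mathbb E}
\newcommand{\vep}{\varepsilon}
\newcommand{\co}{\mathrm c_0}
\newcommand{\coo}{\mathrm c_{00}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
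\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Semistability and quotients of $L_p$]{Semistability and geometry of quotients of $L_p$-spaces and $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B03, 46B06, 46B25, 46L52}

\begin{abstract}
We prove that every infinite-dimensional Banach space quotient of $C[0,1]$, or of any $C^*$-algebra, contains $\co$ or some $\ell_q$. This is the dual form of Aldous' theorem on subspaces of $L_1$. It follows from our main result: for $1<p<\infty$, every infinite-dimensional subspace of a quotient of an $L_p$-space, commutative or not, has $\ell_q$ both as a subspace and as a quotient, where $q$ is its type index if $p\le2$ and its cotype index if $p\ge 2$. Quotients of $L_p$ need not be stable, so the Krivine-Maurey theorem does not apply. We replace stability by an isomorphic notion, called semistability, and prevent the accumulation of constants by a transfinite construction. We also show that the $L_4$- and $L_6$-spaces of the hyperfinite $\mathrm{II}_1$ factor admit equivalent stable norms, which answers a question of Baudier for these two exponents.
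\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which Banach spaces contain one of the classical sequence spaces? At the finite-dimensional level they all do. For an infinite-dimensional Banach space $\X$, let $p(\X)$ be the supremum of the exponents for which it has Rademacher type, and $q(\X)$ the infimum of those for which it has cotype. Maurey and Pisier \cite{MP76} proved that $\ell_{p(\X)}$ and $\ell_{q(\X)}$ are finitely representable in $\X$. Tsirelson's space \cite{Tsi74}, which contains neither $\co$ nor any $\ell_q$, shows that these finite-dimensional pieces cannot always be assembled.

The deepest positive results concern subspaces of $L_1$. Aldous \cite{Ald81} proved that every infinite-dimensional subspace $\X$ of $L_1$ contains some $\ell_q$, and Guerre and Levy \cite{GL83} showed that one can take $q=p(\X)$. Krivine and Maurey \cite{KM81} isolated the relevant property. A norm is \emph{stable} if
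$$\lim_{m,\cU}\lim_{n,\mathcal V}\|x_m+y_n\|=\lim_{n,\mathcal V}\lim_{m,\cU}\|x_m+y_n\|$$
for all bounded sequences and all ultrafilters. The spaces $L_p$, $1\le p<\infty$, are stable, and every infinite-dimensional stable space contains some $\ell_q$. Stability has since become a basic tool in nonlinear embedding theory as well; see \cite{Kal07} and Baudier's account \cite{Bau}, which is the starting point of this article.

As stressed in \cite{Bau}, stability is an isometric condition, and it is easily destroyed. It fails for noncommutative $L_p$-spaces, $p\neq2$, of algebras that are not of type I \cite{Mar97}. It also behaves badly under quotients (see \cite{BR89}), and Example \ref{ex:unstable} below gives an unstable quotient of $L_p[0,1]$ for each $p\ne2$. Its known isomorphic relaxations, namely upper stability \cite{Bau} and asymptotic symmetry \cite{JKO06}, do not produce copies of $\ell_q$, since both hold in Tsirelson-type spaces \cite{BSZ,JKO06}. Our main result is that the conclusions of Aldous and of Guerre and Levy nevertheless survive the passage to quotients.

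\begin{theo}\label{thm:main}
Let $1<p<\infty$, let $\M$ be a von Neumann algebra, and let $\X$ be an infinite-dimensional subspace of a quotient of $L_p(\M)$. Put $q=p(\X)$ if $p\le 2$ and $q=q(\X)$ if $p\ge2$. Then $\X$ has a subspace isomorphic to $\ell_q$ and a quotient isomorphic to $\ell_q$.
\end{theo}

Subspaces are closed, and the scalars may be real or complex. In the real case $L_p(\M)$ is regarded as a real space, so the real spaces $L_p(\mu)$ are covered.

To the best of our knowledge, Theorem \ref{thm:main} is new already for $L_p[0,1]$, even without the identification of $q$. In the commutative case it concerns a well-known class: by Kwapie\'n's theorem \cite{Kwa72}, these are, up to isomorphism, the spaces $\X$ such that every operator on $L_p$ extends boundedly to $L_p(\X)$. Subspaces of quotients of $\ell_p$ were studied by Johnson and Zippin \cite{JZ72}. For $p<2$, the existence of some $\ell_q$ in a quotient of $L_p$ (though not in the subspaces of that quotient) follows by duality from the Kadec-Pe\l czy\'nski dichotomy \cite{KP62}. For quotients of $L_p$ with $p>2$, dualizing Aldous' theorem gives $\ell_q$ only as a quotient. The special case of subspaces of $L_p(\M)$, $p<2$, is the subject of \cite[Problem 0.1]{JKO06}; our concern here is with quotients.

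Combined with classical factorization theorems, the case $p>2$ yields the dual form of Aldous' theorem. Quotients are always meant in the Banach space sense.

\begin{theo}\label{thm:CK}
Every infinite-dimensional quotient of a $C^*$-algebra, for instance of $C[0,1]$ or $\ell_\infty$, contains $\co$ or $\ell_q$ for some $q\in[2,\infty)$. If the quotient is reflexive, then each of its infinite-dimensional subspaces $\Y$ contains $\ell_{q(\Y)}$.
\end{theo}

We also obtain new information on the spaces considered by Aldous, and a nonlinear consequence.

\begin{coro}\label{cor:L1}
Every infinite-dimensional reflexive subspace $\X$ of $L_1$, or of the predual of a von Neumann algebra, has a quotient isomorphic to $\ell_{p(\X)}$.
\end{coro}

\begin{coro}\label{cor:coarse}
If an infinite-dimensional real Banach space admits a coarse bi-Lipschitz embedding into a quotient of $L_p[0,1]$, $1<p<\infty$, then it contains some $\ell_q$.
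\end{coro}

The main difficulty is the following. The Krivine-Maurey argument alternates convolutions and limits an unbounded number of times, which costs nothing when one works with identities. In a quotient of $L_p$ we only have inequalities of Rosenthal type, and each use of them loses a constant. We get around this by placing all the iterated limits inside a single independent family, indexed by ordinals. Every estimate then needs only a bounded number of applications of the inequalities. Three ideas are borrowed from the classical theory: approximate eigenvectors of a doubling operator \cite{Kri76}, the choice of a point of continuity in a space of types \cite{KM81}, and the construction of a first type from finite-dimensional data \cite{GL83}.

Section \ref{sec:semi} introduces semistability and contains the transfinite construction. Section \ref{sec:quot} shows that subspaces of quotients of $L_p(\M)$ are semistable. In Section \ref{sec:extract} we pass from types to subspaces and complete the proofs. Section \ref{sec:final} deals with stable renormings and open problems.

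\section{Semistability: an isomorphic substitute for stability}\label{sec:semi}

In this section $\X$ is a reflexive Banach space. A \emph{map} is a function that is bounded on bounded sets; no continuity is required. The letter $\E$ denotes the average over independent signs $\vep_i$, and $\coo(I)$ is the space of finitely supported real families on $I$.

\subsection{Types and independent families}

An ultrafilter $\sP$ on a power $\X^I$ is \emph{bounded} if each of its marginals on $\X$ contains a bounded set. Let $f$ be a map of finitely many coordinates with values in a reflexive space. We write $\sP[f]$ for its weak limit along $\sP$, so that $\|\sP[f]\|\le\sP[\|f\|]$. On scalar maps, $\sP[\cdot]$ commutes with all continuous operations. We say that $f$ is \emph{centered} if $\sP[f]=0$, and we put $f^\circ=f-\sP[f]$.

By a \emph{type} we mean a bounded ultrafilter $\sigma$ on $\X$ with $\sigma[x]=0$, and we set $\|\sigma\|=\sigma[\|x\|]$. Thus our types are weakly null, and they carry more information than those of \cite{KM81}. In the Stone-\v Cech compactification of the discrete set $\X$ the bounded ultrafilters form an open set, in which the set $\cT$ of types is closed. Hence $\cT$ is locally compact and Hausdorff. The function $\sigma\mapsto\sigma[f]$ is continuous for every scalar map $f$, and the types of norm one form a compact set.

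The next definition is modeled on the link between double limits and weak compactness \cite{Gro52}.

\begin{defi}
An \emph{independent family} on $I$ is a bounded ultrafilter $\sP$ on $\X^I$, whose marginals are types, such that
$$\sP[\langle f,g\rangle]=\langle\sP[f],\sP[g]\rangle$$
whenever $f$ and $g$ are maps into a reflexive space and its dual which depend on disjoint finite sets of coordinates. For $b\in\coo(I)$, the type $\tp(b)$ is the image of $\sP$ under $\xi\mapsto b\cdot\xi=\sum_ib_i\xi_i$.
\end{defi}

A single type is an independent family. If $b^1,\dots,b^n$ have disjoint supports, then the image of $\sP$ under $\xi\mapsto(b^k\cdot\xi)_{k\le n}$ is again independent.

\begin{lemm}\label{lem:indep}
Let $\sP$ be an independent family on $I$.
\begin{enumerate}[(i)]
\item If $\sP'$ is an independent family on $I'$, then the product ultrafilter, given by $(\sP\otimes\sP')[f]=\sP[\xi\mapsto\sP'[f(\xi,\cdot)]]$, is an independent family on $I\sqcup I'$.
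\item Let $b_\iota\in\coo(I)$ satisfy $\|\tp(b_\iota)\|=1$. Let $\cU$ be an ultrafilter on the indices $\iota$ such that each $i\in I$ lies outside $\supp b_\iota$ for $\cU$-almost all $\iota$. Then $\sP$ extends to an independent family on $I\sqcup\{\alpha\}$ in which
\begin{equation}\label{eq:limit}
\tp(z+te_\alpha)=\lim_{\iota,\cU}\tp(z+tb_\iota)\qquad(z\in\coo(I),\ t\in\mathbb R).
\end{equation}
\item Let $y_i=f_i(\xi_i)$ for finitely many $i\in I$, where the $f_i$ are maps into a reflexive space. For all signs,
$$\tfrac12\sP\Big[\Big\|\sum y_i^\circ\Big\|\Big]\le\sP\Big[\Big\|\sum\vep_iy_i^\circ\Big\|\Big]\le2\sP\Big[\Big\|\sum y_i^\circ\Big\|\Big],$$
and $\sP[\|\sum y_i^\circ\|]\le4\,\sP[\E\|\sum\vep_iy_i\|]$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (i), apply the independence of $\sP'$ for each fixed $\xi$, and then that of $\sP$.

For (ii), let $\sP'$ be the limit along $\cU$ of the images of $\sP$ under $\xi\mapsto(\xi,b_\iota\cdot\xi)$. It extends $\sP$ and satisfies \eqref{eq:limit}, and its new marginal is a type of norm one. Let $f$ and $g$ depend on disjoint finite sets, with $f$ not depending on the coordinate $\alpha$. For almost all $\iota$, the maps $f$ and $g_\iota(\xi)=g(\xi,b_\iota\cdot\xi)$ depend on disjoint subsets of $I$. Therefore
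$$\sP'[\langle f,g\rangle]=\lim_{\iota,\cU}\langle\sP[f],\sP[g_\iota]\rangle=\langle\sP'[f],\sP'[g]\rangle.$$

For (iii), fix a set $J$ of indices and let $g$ be a norming functional of $\sum_{i\in J}y_i^\circ$, chosen as a function of $(\xi_i)_{i\in J}$. Then $\sP[\langle y_i^\circ,g\rangle]=0$ for $i\notin J$, so $\sP[\|\sum_{J}y_i^\circ\|]\le\sP[\|\sum y_i^\circ\|]$. This gives the right-hand inequality, and the left-hand one follows on replacing $f_i$ by $\vep_if_i$. For the last assertion, use in addition $\|\sum\vep_i\sP[y_i]\|\le\sP[\|\sum\vep_iy_i\|]$.
\end{proof}

\subsection{Semistable spaces}

A seminorm on $\coo$ is \emph{symmetric} if it is invariant under permutations and changes of signs. It is then monotone in the moduli of the entries, and it makes sense on every $\coo(I)$.

\begin{defi}
A reflexive space $\X$ is \emph{semistable from above} (resp.\ \emph{from below}) if there are $K\ge1$ and symmetric seminorms $(N_\sigma)_{\sigma\in\cT}$ on $\coo$ with the following properties.
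\begin{enumerate}[(i)]
\item In every independent family whose marginals are all equal to $\sigma$, one has $K^{-1}N_\sigma(b)\le\|\tp(b)\|\le KN_\sigma(b)$ for all $b$.
\item For every $a\in\coo$, the function $\sigma\mapsto N_\sigma(a)$ is upper (resp.\ lower) semicontinuous.
\end{enumerate}
The \emph{critical exponent} is $q=p(\X)$ (resp.\ $q=q(\X)$).
\end{defi}

For the rest of this section $\X$ is semistable and $1<q<\infty$. Put $\theta=2^{-1/q}$, and let $v_j$ be a vector with $2^j$ nonzero entries, all equal to $\theta^j$. A type $\sigma$ is \emph{critical} if $\|\sigma\|=1$ and $\log N_\sigma(v_j)=o(j)$.

\begin{lemm}\label{lem:critical}
Let $\|\sigma\|=1$. If $\X$ is semistable from above and $\inf_jN_\sigma(v_j)>0$, or if $\X$ is semistable from below and $\sup_jN_\sigma(v_j)<\infty$, then $\sigma$ is critical.
\end{lemm}

\begin{proof}
Apply Lemma \ref{lem:indep}(iii) to the product of $2^j$ copies of $\sigma$. In the first case, Rademacher type gives $N_\sigma(v_j)\le C_r2^{j/r-j/q}$ for every $r\in[1,q)$. In the second, cotype gives $N_\sigma(v_j)\ge c_r2^{j/r-j/q}$ for every $r>q$.
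\end{proof}

We write $\oplus$ for the sum of disjointly supported copies of vectors. A \emph{rearrangement} of a vector is a vector with the same nonzero entries, counted with multiplicity. The \emph{defect} of $b$ is
$$\delta_\sigma(b)=\inf N_\sigma(b'-b''),$$
where $b'$ runs over the rearrangements of $b$ and $b''$ over those of $\theta b\oplus\theta b$. Clearly
\begin{equation}\label{eq:subadd}
\delta_\sigma(b\oplus tb')\le\delta_\sigma(b)+|t|\,\delta_\sigma(b').
\end{equation}
No constant is lost in \eqref{eq:subadd}, and this is what will allow us to iterate. Let $\cD$ be the countable set of vectors $(\theta^{j_1},\dots,\theta^{j_n})$, with integers $j_i\ge0$, such that $\sum2^{-j_i}=1$. It contains every $v_j$.

\begin{lemm}\label{lem:defect}
\begin{enumerate}[(i)]
\item If $\sigma$ is critical, then $\inf_{b\ne0}\delta_\sigma(b)/N_\sigma(b)=0$.
\item Let $\tau=\tp(b)$ in an independent family whose marginals all equal $\sigma$. If $a\in\cD$ has $n$ entries, then
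$$K^{-3}\|\tau\|-n\delta_\sigma(b)\le N_\tau(a)\le K^3\|\tau\|+K^2n\delta_\sigma(b).$$
\end{enumerate}
\end{lemm}

\begin{proof}
(i) Take the $v_j$ with disjoint supports, fix $0<r<1$, and let $b=\sum_{j=0}^{2J}r^{|j-J|}v_j$. Then $\sum_{j=0}^{2J}r^{|j-J|}v_{j+1}$ is a rearrangement of $\theta b\oplus\theta b$. Comparing coefficients gives
$$\delta_\sigma(b)\le(r^{-1}-1)N_\sigma(b)+r^J\big(N_\sigma(v_0)+N_\sigma(v_{2J+1})\big).$$
Since $N_\sigma(b)\ge N_\sigma(v_J)$ and $\sigma$ is critical, the last term is $o(N_\sigma(b))$ as $J\to\infty$. Now let $r\to1$.

(ii) The product of $n$ copies of the family is independent with marginals $\sigma$. The $n$ copies of $b$ in it give an independent family with marginals $\tau$. Hence $N_\tau(a)$ and $N_\sigma(\bigoplus_ia_ib)$ agree up to a factor $K^2$.

If $n\ge2$, the smallest entry $\theta^j$ of $a$ occurs an even number of times. Replacing two of its occurrences by a single $\theta^{j-1}$ keeps $a$ in $\cD$ and changes $N_\sigma(\bigoplus_ia_ib)$ by at most $\delta_\sigma(b)$. After $n-1$ such steps we reach $N_\sigma(b)$, which agrees with $\|\tau\|$ up to a factor $K$.
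\end{proof}

\subsection{A transfinite construction of $\ell_q$-types}

\begin{theo}\label{thm:type}
Let $\X$ be semistable with critical exponent $q\in(1,\infty)$. If $\X$ has a critical type, then it has a type $\sigma$ such that $N_\sigma$ is equivalent to the norm of $\ell_q$.
\end{theo}

\begin{proof}
We look for a closed set of types in which the types of vectors with arbitrarily small defect are dense. Let $\Lambda$ be an uncountable cardinal larger than the number of closed subsets of $\cT$.

\smallskip
\noindent\underline{Step 1.} Construction of a long independent family.

We define compatible independent families on the ordinals $\alpha\le\Lambda$. Every marginal $\sigma_\alpha$ will be critical, and $\sigma_{\alpha+1}=\sigma_\alpha$. On the finite ordinals we take products of copies of a given critical type. On a limit ordinal we take any ultrafilter extending all the previous ones. It is independent, since independence involves finitely many coordinates at a time.

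It remains to adjoin a coordinate $\alpha=\lambda+m$, where $\lambda$ is a nonzero limit ordinal and $m<\omega$. For $\beta<\lambda$, the interval $[\beta,\beta+\omega)$ is contained in $\lambda$, and all its marginals equal $\sigma_\beta$. By Lemma \ref{lem:defect}(i) we can fix, once and for all, vectors
$$b_{\beta,k}\in\coo([\beta,\beta+\omega)),\qquad\|\tp(b_{\beta,k})\|=1,\qquad\delta_{\sigma_\beta}(b_{\beta,k})\le1/k\qquad(k\ge1).$$
Fix also an ultrafilter $\cU_\lambda$ on the pairs $(\beta,k)$ along which $\beta\to\lambda$ and $k\to\infty$. We adjoin $\alpha$ by Lemma \ref{lem:indep}(ii), using these vectors and this ultrafilter. Thus
\begin{equation}\label{eq:replace}
\tp(z+te_\alpha)=\lim_{\cU_\lambda}\tp(z+tb_{\beta,k})\qquad(z\in\coo(\alpha),\ t\in\mathbb R).
\end{equation}
In particular $\sigma_\alpha=\lim_{\cU_\lambda}\tp(b_{\beta,k})$ has norm one and does not depend on $m$. By Lemma \ref{lem:defect}(ii), the limit of $N_{\tp(b_{\beta,k})}(v_j)$ lies in $[K^{-3},K^3]$ for every $j$. Upper semicontinuity then gives $N_{\sigma_\alpha}(v_j)\ge K^{-3}$, and lower semicontinuity gives $N_{\sigma_\alpha}(v_j)\le K^3$. In either case $\sigma_\alpha$ is critical, by Lemma \ref{lem:critical}.

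\smallskip
\noindent\underline{Step 2.} Stabilization.

For a limit ordinal $\mu<\Lambda$, let $C_\mu$ be the closure in $\cT$ of $\{\tp(z)\colon z\in\coo([\mu,\Lambda))\}$. These sets decrease, so by the choice of $\Lambda$ there is $\mu$ with $C_\mu=C_{\mu+\omega}$. Put $L=[\mu,\mu+\omega)$ and $\delta=\delta_{\sigma_\mu}$, and write $z|_L$ for the restriction of $z$ to $L$. We claim the following.
\begin{quote}
If $z\in\coo([\mu,\Lambda))$, $O$ is an open set containing $\tp(z)$, and $\vep>0$, then there is $b\in\coo(L)$ with $\tp(b)\in O$ and $\delta(b)\le\delta(z|_L)+\vep$.
\end{quote}
If $z$ is supported in $L$, take $b=z$. Otherwise we argue by induction on $\alpha=\max\supp z$. Write $\alpha=\lambda+m$, so that $\lambda\ge\mu+\omega$, and write $z=z'+te_\alpha$ with $z'\in\coo(\alpha)$. By \eqref{eq:replace} there is a pair $(\beta,k)$ with $\mu\le\beta<\lambda$ and $|t|/k\le\vep/2$ such that $b_{\beta,k}$ is disjoint from $z'$ and the vector $z''=z'+tb_{\beta,k}$ satisfies $\tp(z'')\in O$.

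The interval $[\beta,\beta+\omega)$ is either contained in $L$ or disjoint from it. In both cases $\delta(z''|_L)\le\delta(z|_L)+\vep/2$, by \eqref{eq:subadd}. Since $\max\supp z''<\alpha$, the induction hypothesis, applied to $z''$ and $\vep/2$, proves the claim.

Apply the claim to vectors $z$ supported in $[\mu+\omega,\Lambda)$. Their types are dense in $C_{\mu+\omega}=C_\mu$, and $z|_L=0$. Therefore
\begin{equation}\label{eq:dense}
\{\tp(b)\colon b\in\coo(L),\ \delta(b)\le\vep\}\text{ is a dense subset of }C_\mu\text{ for every }\vep>0.
\end{equation}

\smallskip
\noindent\underline{Step 3.} Choice of a generic type.

The set $C=\{\tau\in C_\mu\colon\|\tau\|>0\}$ is nonempty and locally compact. A real semicontinuous function is continuous outside a meager set. By Baire's theorem there is thus a point $\sigma\in C$ at which the restrictions to $C$ of all the functions $\tau\mapsto N_\tau(a)$, $a\in\cD$, are continuous. From \eqref{eq:dense} and Lemma \ref{lem:defect}(ii) we get
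$$K^{-3}\|\sigma\|\le N_\sigma(a)\le K^3\|\sigma\|\qquad(a\in\cD).$$

Finally let $\|a\|_q=1$, and let $a'$ be obtained by rounding each nonzero $|a_i|$ down to a power of $\theta$. Then $\theta|a|\le a'\le|a|$ and $\frac12\le\|a'\|_q^q\le1$. The vector $a'$ can be completed to an element of $\cD$. Moreover, a suitable number of the largest entries of $a'\oplus a'$ form an element of $\cD$. Hence $\frac12K^{-3}\|\sigma\|\le N_\sigma(a)\le\theta^{-1}K^3\|\sigma\|$.
\end{proof}

\section{Semistability of subspaces of quotients of $L_p$-spaces}\label{sec:quot}

We first check that stability itself is not available.

\begin{exam}\label{ex:unstable}
For $1<p<\infty$, $p\ne2$, the space $L_p[0,1]$ has a quotient whose norm is not stable.
\end{exam}

Let $g_m,g'_n$ be independent standard Gaussian variables, and divide $L_p$ by the closed span of the functions $z_{mn}=(g_m^2-1)g_n'$ with $m<n$. Put $G=(g_m+g'_n)/\sqrt2$. The norming functional of $G$ is proportional to $|G|^{p-2}G$, which annihilates $z_{kl}$ for $(k,l)\ne(m,n)$. So for $m>n$ the quotient norm of $G$ is $\|G\|_p$. On the other hand, the conditional expectation of $z_{mn}$ given $G$ is $2^{-3/2}(G^3-3G)$. Hence the integral of $|G|^{p-2}Gz_{mn}$ is $2^{-3/2}(p-2)\|G\|_p^p\ne0$. For $m<n$ the quotient norm of $G$ is therefore smaller than $\|G\|_p$ by a fixed amount.

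\subsection{The setting}

We refer to \cite{PX03} for Haagerup's spaces $L_r=L_r(\M)$, the functional $\tr$, H\"older's inequality and duality. The reader interested only in the classical case may read $\tr$ as the integral. Put $Q(y)=\frac12(y^*y+yy^*)$. We use the following known facts.

\begin{enumerate}
\item[(F1)] \emph{Clarkson's inequality} \cite{PX03}. For $1<r\le2$,
$$\|x+y\|_r^r+\|x-y\|_r^r\le2(\|x\|_r^r+\|y\|_r^r).$$
It passes to quotients, and it implies $\E\|\sum\vep_ix_i\|_r^r\le\sum\|x_i\|_r^r$.
\item[(F2)] \emph{Khintchine's inequality} \cite{LP86,PX03}. For $1<r<\infty$,
$$\E\Big\|\sum\vep_iy_i\Big\|_r\le C_r\Big\|\sum Q(y_i)\Big\|_{r/2}^{1/2}.$$
\item[(F3)] \emph{The Powers-St\o rmer inequality}, in the general form due to Ando and Kosaki (see \cite{Ric15}). For positive $u,v$ in an algebra with a finite trace and $0<\eta<1$, one has $\|u^\eta-v^\eta\|_{2/\eta}\le\|u-v\|_2^\eta$.
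\item[(F4)] \emph{Haagerup's reduction} \cite{HJX10}. A $\sigma$-finite algebra $\M$ is contained in an algebra $\cN$ which has an increasing sequence of subalgebras $\cN_n$ with faithful normal finite traces, such that $\bigcup_nL_r(\cN_n)$ is dense in $L_r(\cN)$ for $r<\infty$. Here $\M$ and the $\cN_n$ are ranges of conditional expectations that preserve a common faithful normal state.
\item[(F5)] \emph{The minimax theorem.} Let $H$ be a closed convex subset of a reflexive space and $F$ a convex set. Let $\mathcal L\colon H\times F\to\mathbb R$ be convex and lower semicontinuous in the first variable and concave in the second. If $H$ is bounded, or if some $\mathcal L(\cdot,f)$ is coercive, then $\min_H\sup_F\mathcal L=\sup_F\inf_H\mathcal L$.
\end{enumerate}

From now on $2<s<\infty$, $s'$ is the conjugate exponent, and $\M$ is $\sigma$-finite. We fix a subspace $\fE$ of $L_s$ and a metric quotient map $\pi\colon\fE\to\W$, and we put $\V=\W^*$. The subspaces of quotients of $L_s$ are exactly the spaces $\W$ of this form, and those of $L_{s'}$ are exactly the spaces $\V$. In this section $\lesssim$ hides constants that depend only on $s$.

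Let $\kappa=s/(s-2)$ be the conjugate exponent of $s/2$. The letter $h$ always denotes a positive element of $L_\kappa$. Put $\gamma(h)=c_s\|h\|_\kappa^\kappa$, where $c_s$ is chosen so that
\begin{equation}\label{eq:gamma}
\sup_h\big(\tr(hg)-\gamma(h)\big)=\|g\|_{s/2}^{s/2}\qquad(g\in L_{s/2},\ g\ge0).
\end{equation}
We define convex functions on $\fE$, $\W$ and $\V$ by
\begin{gather*}
\Theta_h(y)=\tr(hQ(y))+\|y\|^s,\qquad\Psi_h(w)=\inf_{\pi y=w}\Theta_h(y),\\
\Phi_h(v)=\sup_{y\in\fE}\big(\re\langle v,\pi y\rangle-\Theta_h(y)\big).
\end{gather*}
The formula for $\Theta_h$ also makes sense on all of $L_s$. The function $\Phi_h$ is the Fenchel conjugate of $\Psi_h$, and
$$0\le\Phi_h(v)\le\|v\|^{s'},\qquad0\le\Psi_h(w)\le\|h\|_\kappa\|w\|^2+\|w\|^s.$$

\subsection{Inequalities of Rosenthal type}

One half of the required estimates holds for arbitrary vectors.

\begin{lemm}\label{lem:rad}
For every $h$ and all finite families $(u_i)$ in $\V$ and $(w_i)$ in $\W$,
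$$\E\Big\|\sum\vep_iu_i\Big\|^{s'}\lesssim\gamma(h)+\sum\Phi_h(u_i),\qquad\sum\Psi_h(w_i)-\gamma(h)\le2\,\E\Big\|\sum\vep_iw_i\Big\|^s.$$
\end{lemm}

\begin{proof}
Let $F\colon\{-1,1\}^n\to\fE$ and $y_i=\E\vep_iF$. Dualizing (F1) gives $\sum\|y_i\|^s\le\E\|F\|^s$. Also $\sum Q(y_i)\le\E Q(F)$, the difference being $\E Q(F-\sum\vep_iy_i)$. By \eqref{eq:gamma},
$$\sum\Theta_h(y_i)-\gamma(h)\le2\,\E\|F\|^s.$$
If $F$ is a norm-preserving pointwise lift of $\sum\vep_iw_i$, then $\pi y_i=w_i$, and the second inequality follows. For arbitrary $F$ we get
$$\E\Big(\re\Big\langle\sum\vep_iu_i,\pi F\Big\rangle-2\|F\|^s\Big)\le\gamma(h)+\sum\Phi_h(u_i).$$
The supremum of the left side over $F$ is a constant multiple of $\E\|\sum\vep_iu_i\|^{s'}$.
\end{proof}

The other half needs independence. For a type $\sigma$ on a reflexive space $\X$ and a tuple $f=(f_1,\dots,f_n)$ of maps from $\X$ to $\fE$, put
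\begin{equation}\label{eq:triple}
|f|_\sigma^s=\sum\sigma[\|f_i\|^s]+\Big\|\sum\sigma[Q(f_i)]\Big\|_{s/2}^{s/2}=\sup_h\Big(\sum\sigma[\Theta_h(f_i)]-\gamma(h)\Big).
\end{equation}
This expression is convex, even and homogeneous, so $|\cdot|_\sigma$ is a seminorm. It is invariant under permutations of the components. The next lemma is a version of Rosenthal's inequality \cite{Ros70,JX08}. The usual symmetrization proof applies to our notion of independence.

\begin{lemm}\label{lem:ros}
If $\sP$ is an independent family whose marginals all equal $\sigma$, then $\sP[\|\sum f_i^\circ(\xi_i)\|]\lesssim|f|_\sigma$.
\end{lemm}

\begin{proof}
Put $z_i=Q(f_i(\xi_i))$, $A=\sP[\|\sum z_i\|_{s/2}]$ and $D=(\sum\sigma[\|f_i\|^s])^{1/s}$. By Lemma \ref{lem:indep}(iii) and (F2), the quantity to be estimated is $\lesssim A^{1/2}$.

Write $\sum z_i^2=c^*dc$, where $c$ is the column with entries $z_i^{1/2}$ and $d$ is the diagonal matrix with entries $z_i$. H\"older's inequality gives
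$$\Big\|\sum z_i^2\Big\|_{s/4}\le\Big\|\sum z_i\Big\|_{s/2}\Big(\sum\|z_i\|_{s/2}^{s/2}\Big)^{2/s}.$$
We now apply Lemma \ref{lem:indep}(iii) and (F2) in the reflexive space $L_{s/2}$ and obtain
$$A\le\Big\|\sum\sigma[Q(f_i)]\Big\|_{s/2}+4\,\sP\Big[\E\Big\|\sum\vep_iz_i\Big\|_{s/2}\Big]\lesssim|f|_\sigma^2+A^{1/2}D.$$
Since $D\le|f|_\sigma$, it follows that $A\lesssim|f|_\sigma^2$.
\end{proof}

\begin{prop}\label{prop:semi}
The space $\V$ is semistable from above, with
\begin{equation}\label{eq:NV}
N_\sigma(a)^{s'}=\inf_h\Big(\gamma(h)+\sum\sigma[\Phi_h(a_ix)]\Big)=\sup_f\Big(\sum\sigma[\re\langle a_ix,\pi f_i\rangle]-|f|_\sigma^s\Big).
\end{equation}
The space $\W$ is semistable from below, with
\begin{equation}\label{eq:NW}
N_\sigma(a)^s=\sup_h\Big(\sum\sigma[\Psi_h(a_ix)]-\gamma(h)\Big)=\inf\big\{|f|_\sigma^s\colon\pi f_i(x)=a_ix\text{ for all }i,x\big\}.
\end{equation}
If these spaces are infinite-dimensional, their critical exponents lie in $(1,\infty)$, and each of them has a critical type.
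\end{prop}

\begin{proof}
Choosing almost optimal vectors pointwise, we see that
\begin{equation}\label{eq:affine}
\sigma[\Phi_h(tx)]=\sup_g\sigma[\re\langle tx,\pi g\rangle-\Theta_h(g)],\qquad\sigma[\Psi_h(tx)]=\inf_{\pi g(x)=tx}\sigma[\Theta_h(g)],
\end{equation}
where $g$ runs over maps into $\fE$. These pointwise choices are bounded on bounded sets because $\Theta_h(y)\ge\|y\|^s$. The function $\sigma[\Theta_h(g)]$ is convex in $g$, and affine and continuous in $h$, while $\gamma$ grows superlinearly. So the second equalities in \eqref{eq:NV} and \eqref{eq:NW} follow from (F5) and \eqref{eq:triple}.

The last expressions in \eqref{eq:NV} and \eqref{eq:NW} show that $N_\sigma$ is a symmetric seminorm. In the case of $\V$, homogeneity gives
\begin{equation}\label{eq:dualnorm}
N_\sigma(a)=c_s'\sup\Big\{\sum\sigma[\re\langle a_ix,\pi f_i\rangle]\colon|f|_\sigma\le1\Big\}.
\end{equation}
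The middle expressions are an infimum and a supremum of continuous functions of $\sigma$, which gives the semicontinuity.

Let $\sP$ be an independent family whose marginals all equal $\sigma$. Lemma \ref{lem:indep}(iii) and Lemma \ref{lem:rad} give $\|\tp(a)\|\lesssim N_\sigma(a)$ in $\V$ and $N_\sigma(a)\lesssim\|\tp(a)\|$ in $\W$. For the converse in $\V$, independence and $\sigma[x]=0$ make the cross terms vanish, so Lemma \ref{lem:ros} yields
$$\sum_i\sigma[\re\langle a_ix,\pi f_i\rangle]=\sP\Big[\re\Big\langle a\cdot\xi,\pi\sum_if_i^\circ(\xi_i)\Big\rangle\Big]\lesssim\|\tp(a)\|\,|f|_\sigma.$$
For the converse in $\W$, suppose that $\pi f_i(x)=a_ix$. Then also $\pi f_i^\circ(x)=a_ix$, so $\|\tp(a)\|\lesssim|f|_\sigma$ by Lemma \ref{lem:ros}. This proves semistability.

Now let $\X$ be $\V$ or $\W$, of infinite dimension. By (F1) and duality, its critical exponent $q$ lies in $[s',s]$. By the Maurey-Pisier theorem, for every $m$ there are unit vectors $x_1^m,\dots,x_m^m$ with $\frac12\|a\|_q\le\|\sum a_ix_i^m\|\le2\|a\|_q$ for all real $a$. In the Stone-\v Cech compactification of the unit sphere, take $\tau_i=\lim_mx_i^m$ and $\sigma=\lim_i\tau_i$, both along a free ultrafilter on $\mathbb N$. For every real functional $x^*$ the sequence $(\tau_i[x^*])_i$ belongs to $\ell_{q'}$, and so tends to $0$. Thus $\sigma$ is a type of norm one.

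Apply Lemma \ref{lem:rad} to the vectors $\theta^jx_i^m$, for $2^j$ distinct indices $i$. Pass to the limit in $m$, and then in each of these indices. For every $h$ and $j$ we obtain
$$1\lesssim\gamma(h)+2^j\sigma[\Phi_h(\theta^jx)]\ \text{ in }\V,\qquad2^j\sigma[\Psi_h(\theta^jx)]-\gamma(h)\lesssim1\ \text{ in }\W.$$
That is, $N_\sigma(v_j)\gtrsim1$ in $\V$ and $N_\sigma(v_j)\lesssim1$ in $\W$. By Lemma \ref{lem:critical}, $\sigma$ is critical.
\end{proof}

\section{From types to subspaces}\label{sec:extract}

Theorem \ref{thm:type} only controls sums of a fixed finite length. To build an infinite sequence we need one-step estimates with leading constant one.

\subsection{A second order estimate for the norm}

The following lemma is an elementary scalar inequality when $\M$ is commutative. A related estimate for positive operators appears in \cite{JP08}.

\begin{lemm}\label{lem:taylor}
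For every $z\in L_s$ with $\|z\|\le1$ there is $h$ with $\|h\|_\kappa\le2$ such that
$$\|z+y\|^s+\|z-y\|^s\le2\|z\|^s+C_s\Theta_h(y)\qquad(y\in L_s).$$
\end{lemm}

\begin{proof}
Suppose first that $\tr$ is a finite trace and that $z,y$ are bounded and self-adjoint. Put $J(t)=t|t|^{s-2}$ and $\Delta(y)=\tr((J(z+y)-J(z))y)$. By convexity,
$$\|z+y\|^s+\|z-y\|^s-2\|z\|^s\le s\big(\Delta(y)+\Delta(-y)\big).$$
Let $x=z+y$. Left multiplication by $x$ and right multiplication by $z$ commute on $L_2$. Hence there is a positive measure $\nu$ on $\mathbb R^2$ such that $\tr(\varphi(x)\psi(z))=\int\varphi(\alpha)\psi(\beta)\,d\nu$ for all continuous $\varphi,\psi$. We integrate the scalar inequalities
$$\big(|\alpha|^{s/2}-|\beta|^{s/2}\big)^2\lesssim(J(\alpha)-J(\beta))(\alpha-\beta)\lesssim\big(|\alpha|^{s-2}+|\beta|^{s-2}\big)(\alpha-\beta)^2$$
against $\nu$. With $\Delta=\Delta(y)$, this gives
$$\big\||x|^{s/2}-|z|^{s/2}\big\|_2^2\lesssim\Delta\lesssim\big\||x|^{(s-2)/2}y\big\|_2^2+\big\||z|^{(s-2)/2}y\big\|_2^2.$$
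Let $\eta=(s-2)/s$. By (F3) and the left-hand inequality, $|x|^{(s-2)/2}-|z|^{(s-2)/2}$ has norm $\lesssim\Delta^{\eta/2}$ in $L_{2/\eta}$. The right-hand inequality and H\"older's inequality then give
$$\Delta\lesssim\tr(|z|^{s-2}y^2)+\Delta^\eta\|y\|^2,\qquad\text{whence}\qquad\Delta\lesssim\tr(|z|^{s-2}y^2)+\|y\|^s.$$
The same bound holds for $\Delta(-y)$. For arbitrary bounded $z$ and $y$, apply this to the matrices $\left(\begin{smallmatrix}0&z\\z^*&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&y\\y^*&0\end{smallmatrix}\right)$. We obtain the required inequality with $h=|z|^{s-2}+|z^*|^{s-2}$.

In general we use (F4), and we identify each $L_r(\cN_n)$ with its tracial version. Choose bounded elements $z_n$ in the unit ball of $L_s(\cN_n)$ which converge to $z$. Let $h$ be a weak cluster point in $L_\kappa(\cN)$ of the corresponding $h_n$. Approximating $y$ in the same way, we can pass to the limit in the inequality. Finally we replace $h$ by its conditional expectation onto $L_\kappa(\M)$.
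\end{proof}

\subsection{Controlled sequences of maps}

Fix a type $\sigma$ on a reflexive space $\X$. The next definition is a variant of Milman's modulus of asymptotic smoothness.

\begin{defi}
A sequence of maps $f_j\colon\X\to\Y$, $j\ge2$, is \emph{controlled} if $f_j=Ag_j$, where $A$ is a bounded operator from a Banach space $\Z$ into a Banach space containing $\Y$, and the maps $g_j\colon\X\to\Z$ satisfy, for some constant $C$,
\begin{equation}\label{eq:control}
\sigma[\|z+g_j\|]\le1+C2^{-j}\qquad(z\in\Z,\ \|z\|\le1,\ j\ge2).
\end{equation}
\end{defi}

\begin{lemm}\label{lem:control}
The sequence $(f_j^\circ)$ is controlled in each of the following cases.
\begin{enumerate}[(i)]
\item $f_j\colon\X\to\fE$, and $\sigma[\|f_j\|^s]+\|\sigma[Q(f_j)]\|_{s/2}=O(2^{-j})$.
\item $f_j\colon\X\to\V$, and $\sigma[\Phi_h(f_j)]=O(2^{-j})$ for some $h$ not depending on $j$.
\end{enumerate}
\end{lemm}

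\begin{proof}
We use repeatedly that $\sigma[\|z-g\|]\ge\|z\|$ when $g$ is centered.

(i) The hypothesis passes to $f_j^\circ$, since $\sigma[\|f_j^\circ\|]\le2\sigma[\|f_j\|]$ and $0\le\sigma[Q(f_j^\circ)]=\sigma[Q(f_j)]-Q(\sigma[f_j])$. By Lemma \ref{lem:taylor}, $\sigma[\|z+f_j^\circ\|^s]\le1+O(2^{-j})$, uniformly for $\|z\|\le1$.

(ii) Regard $\V$ as a subspace of $\fE^*$. Then $\Phi_h$ is the restriction of the Fenchel conjugate of $\Theta_h$. We can write $\tr(hQ(y))=\|Ty\|^2$ for an operator $T$ from $\fE$ into a Hilbert space $\mathfrak H$. By Fenchel duality,
$$\Phi_h(v)=\min\big\{\tfrac14\|u\|^2+c_s''\|e\|^{s'}\colon v=T^*u+e,\ u\in\mathfrak H^*,\ e\in\fE^*\big\}.$$
Hence $f_j^\circ=T^*u_j^\circ+e_j^\circ$ for some maps $u_j,e_j$ with $\sigma[\|u_j^\circ\|^2]+\sigma[\|e_j^\circ\|^{s'}]=O(2^{-j})$. Since $\fE^*$ is a quotient of $L_{s'}$, (F1) gives $\sigma[\|z+e_j^\circ\|^{s'}]\le1+2\sigma[\|e_j^\circ\|^{s'}]$ for $\|z\|\le1$. The same holds for $u_j^\circ$ with exponent $2$. So $g_j=(u_j^\circ,e_j^\circ)$ satisfies \eqref{eq:control} in $\mathfrak H^*\oplus_\infty\fE^*$.
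\end{proof}

\begin{lemm}\label{lem:extract}
Let $1<q<\infty$ and $\theta=2^{-1/q}$. Assume that
\begin{enumerate}[(i)]
\item the sequence of maps $x\mapsto\theta^jx$ is controlled;
\item there are $c>0$ and a controlled sequence of centered maps $\varphi_j\colon\X\to\X^*$ such that $\sigma[\re\langle\theta^jx,\varphi_j(x)\rangle]>c2^{-j}$ for all $j\ge2$.
\end{enumerate}
Then $\X$ contains $\ell_q$.
\end{lemm}

\begin{proof}
Using an $\ell_\infty$-sum, we may assume that both sequences are operator images of one sequence $(g_j)$ satisfying \eqref{eq:control}. By convexity and homogeneity,
$$\sigma[\|z+tg_j\|]\le\max\{1,\|z\|\}(1+C2^{-j})\qquad(z\in\Z,\ |t|\le1).$$
Put $\eta=\theta c/16$. We choose $x_3,x_4,\dots$ inductively. At stage $n$, let $D_n$ be the compact set of all sums $\sum_{3\le m<n}t_mg_{j_m}(x_m)$ with $|t_m|\le1$ and $2\le j_m\le m$. We require that $\|x_n\|\le\|\sigma\|+1$ and that, for $2\le j\le n$,
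\begin{gather}
\|z+tg_j(x_n)\|\le\max\{1,\|z\|\}(1+C2^{-j}+2^{-n})\qquad(z\in D_n,\ |t|\le1),\label{eq:step}\\
\re\langle\theta^jx_n,\varphi_j(x_n)\rangle>c2^{-j},\label{eq:diag}\\
|\langle x_m,\varphi_j(x_n)\rangle|+|\langle x_n,\varphi_j(x_m)\rangle|\le\eta4^{-n}\qquad(m<n).\label{eq:cross}
\end{gather}
These conditions hold for $\sigma$-almost all $x_n$. For \eqref{eq:step} this follows from compactness, and for \eqref{eq:cross} from the fact that $x$ and $\varphi_j$ are centered.

Let $(a_n)_{n\ge3}$ be a finitely supported scalar sequence with $\sum|a_n|^q=\frac14$. For $a_n\neq0$, define $j_n\ge2$ by $\theta^{j_n+1}<|a_n|\le\theta^{j_n}$. Let $I$ be the set of those $n$ with $j_n\le n$. Outside $I$ we have $|a_n|^q\le2^{-n-1}$. Hence
$$\tfrac18\le\sum_{n\in I}2^{-j_n}\le\tfrac12,\qquad\Big\|\sum_{n\notin I}a_nx_n\Big\|\le\frac{\|\sigma\|+1}{1-\theta}.$$
Iterating \eqref{eq:step} gives $\|\sum_{n\in I}t_ng_{j_n}(x_n)\|\le e^{C+1}$ whenever $|t_n|\le1$. Consequently both $\sum a_nx_n$ and the functional
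$$x^*=\sum_{n\in I}\frac{\overline{a_n}}{|a_n|}\varphi_{j_n}(x_n)$$
are bounded by a constant that does not depend on $(a_n)$. By \eqref{eq:diag} and \eqref{eq:cross},
$$\re\Big\langle\sum a_nx_n,x^*\Big\rangle\ge\theta c\sum_{n\in I}2^{-j_n}-\eta\sum_nn4^{-n}\ge\frac{\theta c}{16}.$$
Thus $(x_n)$ is equivalent to the canonical basis of $\ell_q$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $p=2$ is trivial, so let $p\ne2$. We first find a subspace isomorphic to $\ell_q$. Passing to a subspace with the same index $q$, we may assume that $\X$ is separable. It is then a quotient of a separable subspace of $L_p(\M)$, and such a subspace lies in $L_p(e\M e)$ for some $\sigma$-finite projection $e$. So we may assume that $\X=\V$ if $p<2$ and $\X=\W$ if $p>2$.

By Proposition \ref{prop:semi} and Theorem \ref{thm:type}, there is a type $\sigma$ on $\X$ such that $N_\sigma$ is equivalent to the norm of $\ell_q$. We verify the two hypotheses of Lemma \ref{lem:extract}. Below, $\lambda=(\lambda_j)_{j\ge2}$ runs over the finitely supported probability vectors, and the positive constants $c,C$ depend neither on $j$ nor on $\lambda$.

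\smallskip
\noindent\underline{Case 1.} $\X=\V$.

Given $\lambda$, let $a$ have $\lceil\lambda_j2^j\rceil$ entries equal to $\theta^j$ for each $j$. Then $\|a\|_q^q\le2$, so by \eqref{eq:NV} there is $h$ with
$$\gamma(h)+\sum_j\lambda_j2^j\sigma[\Phi_h(\theta^jx)]\le C.$$
By \eqref{eq:affine}, the left side is convex, lower semicontinuous and coercive in $h$. It is affine in $\lambda$. So by (F5) a single $h$ works for all $\lambda$. For this $h$ we have $\sigma[\Phi_h(\theta^jx)]\le C2^{-j}$ for all $j\ge2$, and Lemma \ref{lem:control}(ii) gives hypothesis (i).

Next apply \eqref{eq:dualnorm} to $a=v_j$. We get a tuple $f$ of length $2^j$ with $|f|_\sigma\le1$, for which the sum in \eqref{eq:dualnorm} exceeds $c$. Averaging over permutations, we may assume that all its components are equal to one map $f^{(j)}$. Then
$$\sigma[\|f^{(j)}\|^s]\le2^{-j},\qquad\|\sigma[Q(f^{(j)})]\|_{s/2}\le2^{-j},\qquad\sigma[\re\langle\theta^jx,\pi f^{(j)}\rangle]>c2^{-j}.$$
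Centering $f^{(j)}$ does not change the last quantity. By Lemma \ref{lem:control}(i), the maps $\varphi_j=\pi(f^{(j)})^\circ$ satisfy hypothesis (ii).

\smallskip
\noindent\underline{Case 2.} $\X=\W$.

Apply \eqref{eq:NW} to $a=v_j$ and average over permutations. We get a map $f^{(j)}$ with
$$\pi f^{(j)}(x)=\theta^jx,\qquad\sigma[\|f^{(j)}\|^s]+\|\sigma[Q(f^{(j)})]\|_{s/2}\le C2^{-j}.$$
Since $\pi(f^{(j)})^\circ(x)=\theta^jx$ as well, Lemma \ref{lem:control}(i) gives hypothesis (i).

Given $\lambda$, let $a$ have $\lfloor\lambda_j2^j\rfloor$ entries equal to $\theta^j$ for each $j\ge2$. Then $\|a\|_q^q\ge\frac12$, so by \eqref{eq:NW} there is $h$ with
$$\gamma(h)-\sum_j\lambda_j2^j\sigma[\Psi_h(\theta^jx)]\le-c.$$
By \eqref{eq:affine}, the left side is convex and lower semicontinuous in $h$. It is coercive, because $\Psi_h$ grows at most linearly in $h$. Again (F5) provides a single $h$ for all $\lambda$, and then $\sigma[\Psi_h(\theta^jx)]\ge c2^{-j}$ for all $j\ge2$.

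The convex function $\Psi_h$ is Lipschitz on bounded sets. Choosing subgradients, we therefore get maps $\psi_j\colon\W\to\V$ with
$$\re\langle\theta^jx,\psi_j(x)\rangle=\Psi_h(\theta^jx)+\Phi_h(\psi_j(x)).$$
Put $m_j=\sigma[\Phi_h(\psi_j)]$ and $t_j=2^{-j}/\max\{2^{-j},m_j\}$. By convexity, $\sigma[\Phi_h(t_j\psi_j)]\le t_jm_j\le2^{-j}$. On the other hand,
$$\sigma[\re\langle\theta^jx,t_j\psi_j\rangle]\ge t_j(c2^{-j}+m_j)\ge\min\{c,1\}2^{-j}.$$
By Lemma \ref{lem:control}(ii), the maps $\varphi_j=t_j\psi_j^\circ$ satisfy hypothesis (ii).

\smallskip

In both cases Lemma \ref{lem:extract} shows that $\X$ contains $\ell_q$. To obtain a quotient we return to the original space $\X$. Its dual is a subspace of a quotient of $L_{p'}(\M)$. Since $\X$ has nontrivial Rademacher type, Pisier's theorem \cite{Pis82} gives $q(\X^*)=p(\X)'$ and $p(\X^*)=q(\X)'$. By what we have just proved, $\X^*$ contains $\ell_{q'}$. As $\X$ is reflexive, it has a quotient isomorphic to $\ell_q$.
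\end{proof}

For the consequences we need two more published results. First, a reflexive subspace of $L_1(\M)$ embeds isomorphically into $L_r(\M)$ for some $r\in(1,2)$. This is due to Rosenthal \cite{Ros73} in the commutative case and to Junge and Parcet \cite{JP08} in general. Second, an operator on a $C^*$-algebra which is not weakly compact is an isomorphism on some copy of $\co$. This is due to Pe\l czy\'nski \cite{Pel62} for $C(K)$-spaces and to Pfitzner \cite{Pfi94} in general. Corollary \ref{cor:L1} is immediate from the first result and Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:CK}]
Let $\X$ be a quotient of the $C^*$-algebra $\mathcal A$. If $\X$ is not reflexive, then the quotient map is not weakly compact, so $\X$ contains $\co$. If $\X$ is reflexive, then $\X^*$ is a reflexive subspace of $\mathcal A^*=L_1(\mathcal A^{**})$. It thus embeds into $L_r(\mathcal A^{**})$ for some $r\in(1,2)$. Hence $\X$ is isomorphic to a quotient of $L_{r'}(\mathcal A^{**})$, and Theorem \ref{thm:main} applies to each of its infinite-dimensional subspaces.
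\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coarse}]
By Ribe's theorem (see \cite{BL00}), a Banach space that admits a coarse bi-Lipschitz embedding into $\Y$ is crudely finitely representable in $\Y$. It therefore embeds isomorphically into an ultrapower of $\Y$. If $\Y$ is a quotient of $L_p[0,1]$, this ultrapower is a quotient of a space $L_p(\mu)$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Final remarks and open problems}\label{sec:final}

\subsection{Stable renormings of noncommutative $L_p$-spaces}

Let $\cR$ be the hyperfinite $\mathrm{II}_1$ factor. The natural norm of $L_p(\cR)$, $p\ne2$, is not stable \cite{Mar97}, and Baudier \cite[Problem 6]{Bau} asked whether some equivalent norm is. The quadratic map $Q$ provides a positive answer for two exponents.

\begin{prop}
The spaces $L_4(\cR)$ and $L_6(\cR)$ admit equivalent stable norms.
\end{prop}

\begin{proof}
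Let $p=2r$ with $r\in\{2,3\}$. Let $(d_k)_{k\ge0}$ be the martingale difference projections of an increasing sequence of matrix algebras generating $\cR$. They have finite rank. Put $S(x)=\sum_kQ(d_kx)$. By the Burkholder-Gundy inequalities of Pisier and Xu \cite{PX97}, $\|S(x)\|_r^{1/2}$ is an equivalent norm on $L_p(\cR)$. We show that it is stable.

Let $B\colon L_p\times L_p\to L_r$ be the bounded symmetric real-bilinear operator with $B(x,x)=S(x)$. For fixed $x$, the operator $B(x,\cdot)$ is a norm limit of finite rank operators, as one sees by truncating the martingale of $x$. Let $(x_m)$ and $(y_n)$ be bounded sequences, with weak limits $x$ and $y$ along two ultrafilters. Then both iterated limits of $B(x_m,y_n)$ exist in norm and equal $B(x,y)$.

Put $a_m=S(x_m)+2B(x,y)$ and $b_n=S(y_n)$. In either order, the iterated limit of $\|S(x_m+y_n)\|_r^r=\tr(S(x_m+y_n)^r)$ is that of
$$\tr\big((a_m+b_n)^r\big)=\sum_{k=0}^r\binom rk\tr\big(a_m^kb_n^{r-k}\big).$$
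This identity holds because $r\le3$ and $\tr$ is a trace. Each term on the right either depends on one index only, or is a pairing of bounded sequences in a reflexive space and its dual. So its two iterated limits agree.
\end{proof}

For $r=4$ the term $\tr(a_mb_na_mb_n)$ appears and the argument breaks down. We have not been able to settle Baudier's question for any other exponent $p\ne2$. The corresponding question for quotients is also left open.

\begin{prob}
Does every quotient of $L_p[0,1]$, $1<p<\infty$, admit an equivalent stable norm?
\end{prob}

\subsection{Almost isometric copies}

Stable spaces contain $\ell_q$ almost isometrically. Our method is isomorphic by design and does not give this.

\begin{prob}
Does every infinite-dimensional quotient of $L_p[0,1]$, $2<p<\infty$, contain a $(1+\vep)$-isomorphic copy of some $\ell_q$ for every $\vep>0$?
\end{prob}

\end{document}
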